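\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cases}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{definition}[theorem]{\indent Definition}
\newtheorem{lemma}[theorem]{\indent Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{center}
{\large\bf On steady vortex rings and vortex pairs\\ for the compressible Euler equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the three-dimensional compressible Euler equations have smooth vortex rings which travel without change of form through a gas at rest at infinity. The cross-section can be taken close to any smooth columnar vortex with a bounded core that rotates in one direction at subsonic speed. The Mach number need not be small, the pressure law is general, and the core may carry entropy and swirl. We show that the rings move at the speed predicted by Moore in 1985, and we construct travelling vortex pairs in the plane. The solutions maximize a truncated and penalized energy.

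\textbf{Keywords:} Compressible Euler equations; Vortex rings; Subsonic flow; Variational method; Desingularization
\end{abstract}

\section{Introduction}

The subject of this paper is the steady propagation of vortices through an inviscid gas. In $\R^3$ or $\R^2$ the motion of the gas obeys
\begin{numcases}{}
\label{e1}\partial_t\rho+\dv(\rho\bu)=0,\\
\label{e2}\rho\,(\partial_t\bu+\bu\cdot\nabla\bu)+\nabla p=0,\\
\label{e3}\partial_tS+\bu\cdot\nabla S=0.
\end{numcases}
The unknowns are the density $\rho$, the velocity $\bu$ and the entropy $S$. The pressure $p=p(\rho,S)$ is a smooth function on $(0,\infty)\times\R$ with
\begin{equation}\label{eos}
p_\rho>0,\qquad p_{\rho\rho}\ge0,
\end{equation}
and $c=\sqrt{p_\rho}$ is the speed of sound. Polytropic and isothermal gases are examples, and so is the shallow water system. The state at infinity is $(\rho,\bu,S)=(1,0,0)$. We put $p_\infty=p(1,0)$ and $h(\rho,S)=\int_1^\rho p_\rho(\rho',S)\,d\rho'/\rho'$.

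A travelling wave is a solution of the form $(\rho,\bu,S)(\mathbf x-Wt\be_z)$. Its relative velocity $\bv=\bu-W\be_z$ satisfies
\begin{equation}\label{steady}
\dv(\rho\bv)=0,\qquad \rho\,\bv\cdot\nabla\bv+\nabla p=0,\qquad \bv\cdot\nabla S=0.
\end{equation}
An axisymmetric solution has a stream function $\phi(r,z)$ with $r\rho\,(v_r,v_z)=(-\phi_z,\phi_r)$. If the entropy is constant and there is no swirl, \eqref{steady} holds whenever
\begin{equation}\label{lake}
-\frac1{r\rho}\dv\frac{\nabla\phi}{r\rho}=-H'(\phi),\qquad
\frac{|\nabla\phi|^2}{2r^2\rho^2}+h(\rho,0)=H(\phi)
\end{equation}
for some function $H$. The first equation is the steady lake equation with depth $r\rho$. The second makes this depth depend on $\nabla\phi$, so the problem is quasilinear and changes type at the speed of sound.

For an incompressible fluid there is a large theory of steady rings. Fraenkel \cite{Fr} constructed thin rings with a general distribution of vorticity. Variational constructions are due to Fraenkel and Berger \cite{FB}, Friedman and Turkington \cite{FT}, and de Valeriola and Van Schaftingen \cite{DV}. See \cite{AW,QZ,RS} for recent progress, and \cite{CLZ,Tur} for planar vortex pairs.

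For a gas, Moore \cite{Mo} assumed that a thin steady ring exists and computed its speed by a formal expansion. Moore and Pullin studied a pair of hollow vortices \cite{MP1} and an analogue of Hill's vortex \cite{MP2}, numerically and by perturbation series. Further formal results are in \cite{CK,Shi}. The rigorous theory of subsonic flow treats irrotational flows \cite{Bers,Sh} and rotational flows whose streamlines come from an inlet \cite{CHWX,XX}, whereas the streamlines in a vortex core are closed. Fanelli and Feireisl \cite{FF} obtained stationary solutions from the compactly supported flow of Gavrilov \cite{Gav}, but these do not move relative to the surrounding gas. As far as we know, the existence of a travelling vortex ring or vortex pair for \eqref{e1}--\eqref{e3} has remained open, even at small Mach number. We prove it here in the whole subsonic range.

We write $s=|x|$ and $x^\perp=(x_2,-x_1)$ for $x\in\R^2$. The open disc with center $y$ and radius $\ell$ is $B_\ell(y)$, and $B_\ell=B_\ell(0)$. Axisymmetric functions are regarded as functions of $x=(r,z)$ in the half-plane $\Pi=\{r>0\}$, which carries the measure $dx=dr\,dz$.

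\begin{definition}
A columnar vortex is a quadruple $(\bar\rho,\bar v,\bar w,\bar S)$ such that $\bar\rho>0$, $\bar v/s$, $\bar w$ and $\bar S$ are smooth radial functions on $\R^2$, and $\bar p=p(\bar\rho,\bar S)$ satisfies
\begin{equation}\label{balance}
\bar p\,'(s)=\bar\rho\,\bar v^2/s .
\end{equation}
\end{definition}

It describes a steady flow with velocity $\bar v\,x^\perp/s$ in the plane and $\bar w$ normal to it. Let $\bar c=c(\bar\rho,\bar S)$. We take the core radius as the unit of length and assume the following.
\begin{itemize}
\item[(H1)] $\bar v/s>0$ on $[0,\infty)$.
\item[(H2)] For $s\ge1$ one has $\bar v=\kappa/(2\pi s)$ with a constant $\kappa>0$, and $\bar w=\bar S=0$. Moreover $\bar\rho\to1$ as $s\to\infty$.
\item[(H3)] $\bar v<\bar c$ on $[0,\infty)$.
\end{itemize}
Every such column can be bent into a ring.

\begin{theorem}\label{thm1}
Let $(\bar\rho,\bar v,\bar w,\bar S)$ be a columnar vortex satisfying (H1)--(H3). For every small $\ep>0$ there are a point $y^\ep=(R^\ep,0)\in\Pi$ and an axisymmetric travelling wave $(\rho^\ep,\bu^\ep,S^\ep)$ of \eqref{e1}--\eqref{e3} in $\R^3$, with speed
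\begin{equation}\label{W}
W=\frac{\kappa}{4\pi}\,\ep\ln\frac1\ep,
\end{equation}
such that:
\begin{itemize}
\item[(i)] $(\rho^\ep-1,\bu^\ep,S^\ep)\in H^m(\R^3)$ for all $m$, and $\inf\rho^\ep>0$.
\item[(ii)] $\curl\bu^\ep$, $u^\ep_\theta$ and $S^\ep$ vanish outside the solid torus with cross-section $B_{1+o(1)}(y^\ep)$. The circulation around this cross-section is $\kappa$, and $\ep R^\ep\to1$ as $\ep\to0^+$.
\item[(iii)] As $\ep\to0^+$,
\[
(\rho^\ep,(u^\ep_r,u^\ep_z),u^\ep_\theta,S^\ep)(y^\ep+\cdot)\to(\bar\rho,\bar v\,x^\perp/s,\bar w,\bar S)\quad\text{in }C^\infty_{\rm loc}(\R^2).
\]
\item[(iv)] If $\bar S\equiv0$ then $S^\ep\equiv0$, and if $\bar w\equiv0$ then $u^\ep_\theta\equiv0$.
\end{itemize}
\end{theorem}

The vorticity of the column need not be monotone or of one sign, and no nondegeneracy is assumed. The ratio $\bar v/\bar c$ may be arbitrarily close to $1$. There is no bound on $\bar w$, so the theorem also yields rings without shocks whose cores contain a supersonic region.

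The second result relates the speed to the radius.

\begin{theorem}\label{thm2}
The rings constructed for Theorem \ref{thm1} satisfy
\begin{equation}\label{moore}
W=\frac{\kappa}{4\pi R^\ep}\Big(\ln(8R^\ep)-\frac12+A+o(1)\Big),
\end{equation}
where
\[
A=\lim_{\ell\to\infty}\Big(\frac{4\pi^2}{\kappa^2}\int_0^\ell\bar\rho\,(\bar v^2-2\bar w^2)\,s\,ds-\ln\ell\Big).
\]
\end{theorem}

With $\bar\rho$ replaced by $1$, this is the incompressible formula of Fraenkel \cite{Fr} and Saffman \cite{Sa}. If $\bar S=\bar w=0$, then $\bar\rho<1$, so compressibility slows the ring down, as Moore predicted. For an isentropic core in rigid rotation, which is a limit of smooth cores, the expression $A-\frac12$ equals $-\frac14-\frac5{12}M^2+O(M^4)$ with $M=\kappa/(2\pi c(1,0))$. This is the correction found in \cite{Mo}.

The method also works in the plane, where we keep the names $(r,z)$ for the Cartesian coordinates.

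\begin{theorem}\label{thm3}
Let $(\bar\rho,\bar v,0,\bar S)$ be a columnar vortex satisfying (H1)--(H3). For every small $\ep>0$ there is a travelling wave of \eqref{e1}--\eqref{e3} in $\R^2$ with speed $W=\kappa\ep/(4\pi)$, symmetric under reflection in the line $r=0$, such that:
\begin{itemize}
\item[(i)] $(\rho^\ep-1,\bu^\ep,S^\ep)\in H^m(\R^2)$ for all $m$, and $\inf\rho^\ep>0$.
\item[(ii)] The vorticity and the entropy vanish outside the two discs $B_{1+o(1)}((\pm R^\ep,0))$. These have clockwise circulations $\pm\kappa$, and $\ep R^\ep\to1$.
\item[(iii)] $(\rho^\ep,\bu^\ep,S^\ep)((R^\ep,0)+\cdot)\to(\bar\rho,\bar v\,x^\perp/s,\bar S)$ in $C^\infty_{\rm loc}(\R^2)$. If $\bar S\equiv0$ then $S^\ep\equiv0$.
\end{itemize}
\end{theorem}

We do not treat thick rings, non-smooth cores or stability. Nor do we treat cores that rotate at supersonic speed, for which the equation is of mixed type.

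Our approach comes from the work of Cao, Zhan and Zou \cite{CZZ} on the lake equations (see also \cite{CWZ,Tur}). They maximize a penalized energy $\mathcal E=E-\mathcal F$ under an artificial cap that makes existence easy. An expansion of $\mathcal E$ at the order $\ln\frac1\ep$ then locates the vortex, and the resulting estimates show that the cap is never reached. One cannot apply their result to \eqref{lake} with the depth $r\rho$ frozen. A maximizer sits where the lake is deepest, while the density is lowest in the core.

We therefore carry out their scheme for the stream function, with the density eliminated. The speed is truncated below the sonic value, as in Shiffman \cite{Sh}. The penalty $\mathcal F$ is a conjugate function, obtained by maximizing over finitely many perturbations of the Bernoulli function $H$, of size at most $\Lambda$. Like an augmented Lagrangian \cite{He}, it turns the prescribed column into a strict local maximizer. Since every Bernoulli function gives an Euler flow, it does so without destroying the equations. The energy then splits into the energy of a vortex in a lake, which fixes the radius, and a bounded remainder, which fixes the core. Finally all caps are shown to be inactive.

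Sections 2, 3 and 4 contain the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}, respectively.

\section{Proof of Theorem \ref{thm1}}

Let $b=\ep r$, and let $W$ be given by \eqref{W}. The positive constants $C$ and $c_0$ are independent of $\ep$ and of the radius $\ell\ge6$ used below. The symbol $o(1)$ refers to $\ep\to0^+$ with $\ell$ fixed. Time no longer appears, and $t$ denotes a value of the stream function.

\subsection{The truncated Lagrangian}

The stream function of the column is $U(x)=\int_{|x|}^1\bar\rho\bar v\,ds$. A smooth radial function is a smooth function of $s^2$, and $dU/d(s^2)<0$ on $[0,\infty)$ by (H1). Hence there are smooth functions $H,\Sigma,\sigma$ on $(-\infty,U(0)]$ with
\[
H(U)=h(\bar\rho,\bar S)+\tfrac12(\bar v^2+\bar w^2),\qquad \Sigma(U)=\bar S,\qquad \sigma(U)=\bar w .
\]
By (H2) and \eqref{balance}, all three vanish on $(-\infty,0]$. By \eqref{eos}, $h\to\infty$ as $\rho\to\infty$. So the curve $(H-\sigma^2/2,\Sigma)$ lies in the open set $\mathcal O=\{(h(\rho,S),S):\rho>0,\ S\in\R\}$. Extend the three functions smoothly to $\R$, constant near $+\infty$, so that this curve stays in the interior of a compact set $\mathcal Q\subset\mathcal O$. A function that vanishes identically is extended by zero.

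For $(k,S)\in\mathcal O$ define $\varrho(q)$ by Bernoulli's law $h(\varrho,S)=k-q^2/2$, and let $M(q)=q/c(\varrho,S)$. Then
\begin{equation}\label{bern}
\varrho'=-\varrho q/c^2,\qquad (\varrho q)'=\varrho(1-M^2).
\end{equation}
By \eqref{eos}, $M$ is increasing. It tends to infinity as $\varrho\to0$, because then either $c\to0$ or $q\to\infty$. Fix $M_1,M_2$ with $\sup\bar v/\bar c<M_1<M_2<1$. Take a smooth function $0\le\varsigma\le1$ equal to $1$ on $[0,M_1]$ and to $0$ on $[M_2,\infty)$, and set
\[
j(q)=\int_0^q\big[\varsigma(M)\varrho(1-M^2)+1-\varsigma(M)\big]\,dq',\qquad J(w)=\int_0^{|w|}j(q)\,dq .
\]
The first integrand is continued by $1$ after $M$ reaches $M_2$. Define, for $\xi\in\R^2$,
\[
\mathsf L(\xi;k,S)=p(\varrho(0),S)+\max_{w\in\R^2}\{\xi\cdot w-J(w)\}.
\]
This function is smooth. For $(k,S)\in\mathcal Q$ we have $c_0\le j'\le C$, and $\mathsf L=\frac12|\xi|^2+c_1(k,S)|\xi|+c_2(k,S)$ for large $|\xi|$. Therefore
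\begin{equation}\label{growth}
c_0I\le\mathsf L_{\xi\xi}\le CI,\qquad \big|\mathsf L-\tfrac12|\xi|^2\big|+|\partial\mathsf L|\le C(1+|\xi|),\qquad |\partial\mathsf L_\xi|\le C,
\end{equation}
where $\partial$ is any fixed derivative of positive order in $(k,S)$.

We call $(\xi;k,S)$ \emph{physical} if the maximizing $w$ has $M(|w|)<M_1$. Let $P(h,S)$ be the pressure as a function of $h$ and $S$, so that $P_h=\rho$. At physical points $\mathsf L=\xi\cdot w+P(k-|w|^2/2,S)$. With $\rho=\varrho(|w|)$ this gives
\begin{equation}\label{phys}
\mathsf L_\xi=w=\xi/\rho,\qquad \mathsf L_k=\rho,\qquad \mathsf L_S=P_S .
\end{equation}

Choose smooth functions $\chi_1,\chi_2,\dots$ on $\R$ with $\chi_i(0)=0$, whose derivatives form a subset of $C_c^\infty(0,U(0))$ that is dense in the uniform norm. For $\lambda\in\R^n$ with $|\lambda|\le\Lambda$ let $H_\lambda=H+\sum_{i\le n}\lambda_i\chi_i$, and define
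\[
L^\lambda(x,t,\xi)=\mathsf L\Big(\xi;\,H_\lambda(t)+\frac{W^2}2-\frac{\sigma(t)^2}{2b^2},\,\Sigma(t)\Big),\qquad
L^\infty(\xi)=\mathsf L\Big(\xi;\frac{W^2}2,0\Big).
\]
The integer $n$ will be fixed in Lemma \ref{planar}. We use $L^\lambda$ only where $b=1+o(1)$, and we take $\Lambda=\Lambda(n)>0$ so small that the parameters of $\mathsf L$ stay in $\mathcal Q$. Note that $L^\lambda=L^\infty$ for $t\le0$. We write $\bar L^\lambda$ and $\bar L^\infty$ for the same functions with $b=1$ and $W=0$.

\begin{lemma}\label{euler}
Let $\phi$ be smooth, let $\xi=\nabla\phi/b$, and suppose that the arguments of $L^\lambda(x,\phi,\xi)$ are physical. Put
\begin{equation}\label{fields}
\rho=\mathsf L_k,\qquad (v_z,-v_r)=L^\lambda_\xi,\qquad v_\theta=\sigma(\phi)/b,\qquad S=\Sigma(\phi).
\end{equation}
Then $\dv(\rho\bv)=0$, $\bv\cdot\nabla S=0$, and
\[
\rho\,\bv\cdot\nabla\bv+\nabla p=b^{-1}\big(-\dv_x L^\lambda_\xi+bL^\lambda_t\big)\nabla\phi .
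\]
The same holds with $b\equiv1$ if $r,\theta,z$ are read as Cartesian coordinates.
\end{lemma}

\begin{proof}
The first two identities follow from $b\rho(v_r,v_z)=(-\phi_z,\phi_r)$. Let $\omega=\partial_zv_r-\partial_rv_z=-\dv_xL_\xi^\lambda$. Then $\curl\bv=\omega\be_\theta+\rho\sigma'(\phi)(v_r\be_r+v_z\be_z)$, and so
\[
\rho\,\curl\bv\times\bv=\big(\omega/b-\rho\sigma\sigma'/b^2\big)\nabla\phi .
\]
Since $h+|\bv|^2/2=H_\lambda(\phi)+W^2/2$, we also have
\[
\rho\nabla|\bv|^2/2+\nabla p=(\rho H_\lambda'+P_S\Sigma')\nabla\phi .
\]
Add these equations and use $L^\lambda_t=\rho(H_\lambda'-\sigma\sigma'/b^2)+P_S\Sigma'$, which follows from \eqref{phys}.
\end{proof}

For $b=1$, $W=0$, $\lambda=0$ and $\phi=U$, the arguments are physical and \eqref{fields} is the given column. Hence, at $(U,\nabla U)$,
\begin{equation}\label{ELU}
-\dv\bar L^0_\xi+\bar L^0_t=0\quad\text{in }\R^2,\qquad \bar L^0_\xi=-\bar v\,x/s .
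\end{equation}

\subsection{Variational problem}

Let $\mathcal H$ be the completion of $C_c^\infty(\Pi)$ in the norm $(\int_\Pi|\nabla\psi|^2/b)^{1/2}$. By Hardy's inequality it embeds in $H^1_{\rm loc}(\Pi)$. To $\psi\in\mathcal H$ and $\mu\in\R$ we associate
\[
\phi=\psi-\tfrac12W\ep r^2-\mu,\qquad \xi=\nabla\phi/b=\xi_\infty+\nabla\psi/b,\qquad \xi_\infty=(-W,0).
\]
By \eqref{phys} and the radial symmetry of $L^\infty$,
\begin{equation}\label{Linf}
L^\infty_\xi(\xi_\infty)=\xi_\infty,\qquad L^\infty_{\xi\xi}(\xi)=I+O(W^2+|\xi|^2).
\end{equation}
Fix a radial $\eta\in C_c^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$, and let $Z=\eta\nabla U$. A subscript $y$ denotes translation, as in $\eta_y=\eta(\cdot-y)$. Define
\begin{align*}
E&=\kappa\mu-\int_\Pi b\,\big[L^\infty(\xi)-L^\infty(\xi_\infty)-\xi_\infty\cdot(\xi-\xi_\infty)+\eta_y(L^0-L^\infty)\big]\,dx,\\
\mathcal F&=\max_{|\lambda|\le\Lambda}\Big\{\int_\Pi b\,\eta_y(L^\lambda-L^0)\,dx-\Theta(\lambda)\Big\}+\frac n2\Big|\int_\Pi\phi\,Z_y\,dx\Big|^2 .
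\end{align*}
Here the Lagrangians are evaluated at $(x,\phi,\xi)$, and
\[
\Theta(\lambda)=\int_{\R^2}\eta\,(\bar L^\lambda-\bar L^0)(U,\nabla U)\,dx+\frac{|\lambda|^2}{2n}.
\]
The choice $\lambda=0$ shows that $\mathcal F\ge0$. We maximize $\mathcal E=E-\mathcal F$ over
\[
\mathcal A_\ep=\big\{(\psi,\mu,y)\in\mathcal H\times\R\times Y_\ep:\ \|\phi(y+\cdot)-U\|_{L^2(B_3)}\le\delta\big\},
\]
where $Y_\ep=\{y\in\Pi:|\ep y_1-1|\le(\ln\frac1\ep)^{-1/4}\}$. The number $\delta>0$ will also be fixed in Lemma \ref{planar}.

We first separate the unbounded part of $\mathcal E$. Fix a radial $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=\kappa$, and let $N=-\frac1{2\pi}\ln|\cdot|*\zeta$. Let $\mathcal K\zeta_y\in\mathcal H$ solve $-\dv(b^{-1}\nabla\mathcal K\zeta_y)=\zeta_y$. It equals $\ep\int G(\cdot,x')\zeta_y(x')\,dx'$, where
\[
G(x,x')=\frac{\sqrt{rr'}}{2\pi}\,F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad \frac{|\nabla_xG|}{r}\le\frac C{|x-x'|}.
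\]
Moreover $F(\tau)=\ln\frac8{\sqrt\tau}-2+O(\tau\ln\frac1\tau)$ and $F'(\tau)=-\frac1{2\tau}+O(\ln\frac1\tau)$ as $\tau\to0$; see \cite[Section 2]{GS}. Put $a=b^{-1}\nabla\mathcal K\zeta_y$. Then, uniformly for $y\in Y_\ep$,
\begin{equation}\label{a}
|a(x)|\le\frac C{1+|x-y|},\qquad \int_\Pi b|a|^2=\int_\Pi\zeta_y\,\mathcal K\zeta_y\le C\ln\frac1\ep,
\end{equation}
and, locally uniformly in $x$,
\begin{equation}\label{Kloc}
\begin{split}
a(y+x)&=\nabla N(x)+o(1),\\
\mathcal K\zeta_y(y+x)&=\ep y_1\Big[\frac\kappa{2\pi}\big(\ln(8y_1)-2\big)+N(x)\Big]+o(1).
\end{split}
\end{equation}

Write $\xi=\xi_\infty+a+g$ and
\[
D=L^\infty(\xi)-L^\infty(\xi_\infty)-\xi_\infty\cdot(a+g)-\tfrac12|a|^2-a\cdot g .
\]
Since $\int b(\frac12|a|^2+a\cdot g)=\int\zeta_y\psi-\frac12\int\zeta_y\mathcal K\zeta_y$, we obtain the exact splitting
\begin{equation}\label{split}
\mathcal E=\mathcal W(y)-\mathcal R_\ep,
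\end{equation}
where
\begin{align*}
\mathcal W(y)&=\frac12\int_\Pi\zeta_y\,\mathcal K\zeta_y-\frac{W\ep}2\int_\Pi r^2\zeta_y,\\
\mathcal R_\ep&=\int_\Pi\big[bD+\zeta_y\phi+b\,\eta_y(L^0-L^\infty)\big]+\mathcal F .
\end{align*}
The function $\mathcal W$ is the kinetic energy of the vorticity $\zeta_y$ in a lake of depth $b$, minus $W$ times its impulse.

Let $\varpi=(W^2+|a|^2)|a|^2$. By \eqref{Linf}, at $g=0$ we have $D=O(\varpi)$ and $|D_g|^2=O(\varpi)$. Hence \eqref{growth} gives
\begin{equation}\label{D}
c_0|g|^2-C\varpi\le D\le C|g|^2+C\varpi .
\end{equation}
From \eqref{a} and $b\le2+\ep|x-y|$ we get
\begin{equation}\label{tail}
\int_\Pi b\varpi\le C,\qquad \int_{\Pi\setminus B_\ell(y)}b\varpi\le\frac C\ell+o(1).
\end{equation}

\begin{lemma}\label{exist}
For small $\ep$,
\begin{equation}\label{coerc}
\mathcal R_\ep\ge c_0\int_\Pi b|g|^2-C\quad\text{on }\mathcal A_\ep,
\end{equation}
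and $\mathcal E$ has a maximizer in $\mathcal A_\ep$ with $y_2=0$.
\end{lemma}

\begin{proof}
The constraint bounds $\int\zeta_y\phi$, and $|L^0-L^\infty|\le C(1+|g|)$ by \eqref{growth}. Together with \eqref{D}, \eqref{tail} and $\mathcal F\ge0$, this proves \eqref{coerc}.

The class $\mathcal A_\ep$ is nonempty, and the problem is invariant under translations in $z$. Take a maximizing sequence with $y_2=0$. By \eqref{split} and \eqref{coerc}, $\psi$ is bounded in $\mathcal H$, and then the constraint bounds $\mu$. Along a subsequence $\mu$ and $y$ converge, and $\psi$ converges weakly in $\mathcal H$ and strongly in $L^2_{\rm loc}$. The limit is admissible. Apart from continuous terms, $-\mathcal E$ is a maximum over $\lambda$ of integrals that are convex in $\xi$, because $(1-\eta_y)L^\infty+\eta_yL^\lambda$ is convex in $\xi$. These integrals are Lipschitz in $y$, uniformly on bounded sets. Thus $-\mathcal E$ is lower semicontinuous along the sequence.
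\end{proof}

\subsection{The planar problem}

Let $X=\{\varphi\in H^1_{\rm loc}(\R^2):\nabla\varphi\in L^2\}$, with the norm $\|\nabla\varphi\|_{L^2}+\|\varphi\|_{L^2(B_3)}$. Truncation and logarithmic cutoffs show that $C_c^\infty(\R^2)$ is dense in $X$. For $\phi\in N+X$ we define $\mathcal R_0(\phi)$ and $\mathcal F_0(\phi)$ by the formulas for $\mathcal R_\ep$ and $\mathcal F$, with $\Pi$ replaced by $\R^2$ and
\[
b=1,\qquad W=0,\qquad y=0,\qquad a=\nabla N,\qquad g=\nabla(\phi-N).
\]
The estimates above show that $\mathcal R_0$ is finite and continuous on $N+X$. Since $\bar\rho-1=O(s^{-2})$, we have $U\in N+X$. For $\phi=U$ the expression maximized in $\mathcal F_0$ is $-|\lambda|^2/(2n)$, and $\int UZ=0$. Thus $\mathcal F_0(U)=0$.

The next lemma is the reason for our choice of penalty.

\begin{lemma}\label{planar}
There are $n\in\mathbb N$ and $\delta>0$ such that $\mathcal R_0(U+\varphi)>\mathcal R_0(U)$ for all $\varphi\in X\setminus\{0\}$ with $\|\varphi\|_{L^2(B_3)}\le\delta$.
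\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to a quadratic form.} By \eqref{ELU}, the field $\bar L^0_\xi(U,\nabla U)-\nabla N$ vanishes outside $B_1$, and the first variation of $\mathcal R_0-\mathcal F_0$ at $U$ is zero. Let $\mathcal L=(1-\eta)\bar L^\infty+\eta\bar L^0$ and
\[
Q_\phi(f)=\int_{\R^2}\big[\mathcal L_{\xi\xi}\nabla f\cdot\nabla f+2f\,\mathcal L_{t\xi}\cdot\nabla f+\mathcal L_{tt}f^2\big],
\]
with coefficients evaluated at $(x,\phi,\nabla\phi)$. Taylor's formula gives
\begin{equation}\label{taylor}
\mathcal R_0(U+\varphi)-\mathcal R_0(U)=\int_0^1(1-\tau)\,Q_{U+\tau\varphi}(\varphi)\,d\tau+\mathcal F_0(U+\varphi).
\end{equation}
By \eqref{growth},
\[
Q_{U+\tau\varphi}(\varphi)\ge c_0\|\nabla\varphi\|_{L^2}^2-C\int_{B_3}(1+|\nabla\varphi|)\varphi^2 .
\]
Ladyzhenskaya's inequality gives $\int_{B_3}|\nabla\varphi|\varphi^2\le C\|\varphi\|_{L^2(B_3)}\|\varphi\|_X^2$.

Fix $n$ and suppose that no $\delta$ works. Then there are $\varphi_m\ne0$ with $\tau_m:=\|\varphi_m\|_{L^2(B_3)}\to0$ for which \eqref{taylor} is nonpositive. The last two estimates give $\|\varphi_m\|_X\le C\tau_m$ for large $m$. Passing to a subsequence, we may assume that $(\varphi_m,\nabla\varphi_m)\to0$ almost everywhere, and that $f_m=\varphi_m/\tau_m\to f$ weakly in $X$ and strongly in $L^4(B_3)$. In particular $\|f\|_{L^2(B_3)}=1$.

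The coefficients $\mathcal L_{\xi\xi}$ and $\mathcal L_{t\xi}$ converge boundedly almost everywhere, and $\mathcal L_{tt}$ converges in $L^2(B_3)$. Since $\mathcal L_{\xi\xi}$ is positive, $\liminf Q_{U+\tau\varphi_m}(f_m)\ge Q_U(f)$ for each $\tau$.

To estimate the penalty, note that $\partial_{\lambda_i}\bar L^\lambda=\chi_i(t)\mathsf L_k$. By \eqref{bern} and \eqref{phys}, the derivative of $\int\eta\,\chi_i(\phi)\mathsf L_k$ at $\phi=U$, $\lambda=0$ in the direction $f$ is
\[
I_i(f)=\int_{B_1}\Big[\bar\rho\,\chi_i'(U)f+\chi_i(U)\Big(\frac{\bar v}{\bar c^2-\bar v^2}\,\partial_sf+\beta f\Big)\Big]dx .
\]
Here $\beta$ is the $t$-derivative of the density $\mathsf L_k$, a smooth radial function independent of $i$. We test the maximum in $\mathcal F_0(U+\varphi_m)$ with $\lambda_i=n\tau_mI_i(f)$. By \eqref{growth}, the mixed derivatives $\partial_\lambda\bar L^\lambda_t$ and $\partial_\lambda\bar L^\lambda_\xi$ converge in $L^2(B_3)$. The expression in braces is therefore
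\[
\sum_{i\le n}\lambda_iI_i(\varphi_m)-\frac{|\lambda|^2}{2n}+o(\tau_m^2)=\frac{n\tau_m^2}2\sum_{i\le n}I_i(f)^2+o(\tau_m^2).
\]
Dividing \eqref{taylor} by $\tau_m^2$ and letting $m\to\infty$, we find
\begin{equation}\label{quad}
Q_U(f)+n\sum_{i\le n}I_i(f)^2+n\Big|\int fZ\Big|^2\le0,\qquad \|f\|_{L^2(B_3)}=1 .
\end{equation}

If the lemma is false, \eqref{quad} has a solution for every $n$. The form $Q_U$ does not depend on $n$, and $Q_U(f)\ge c_0\|\nabla f\|^2_{L^2}-C\|f\|^2_{L^2(B_3)}$. So these solutions are bounded in $X$, and a weak limit $f$ satisfies
\begin{equation}\label{limitf}
f\neq0,\qquad Q_U(f)\le0,\qquad \int fZ=0,\qquad I_i(f)=0\ \text{ for all }i .
\end{equation}
We show that this is impossible.

\emph{Step 2. The radial part.} Let $f_0(s)$ be the angular mean of $f$. Recall that $U'=-\bar\rho\bar v$. By the density of the $\chi_i'$, the conditions $I_i(f)=0$ imply
\[
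\int_0^1\Big[-\chi'\,\frac s{\bar v}\,f_0+\chi\,s\Big(\frac{\bar v}{\bar c^2-\bar v^2}f_0'+\beta f_0\Big)\Big]ds=0
\]
for every $\chi(s)$ with $\chi'\in C_c^\infty(0,1)$ and $\chi(1)=0$. Taking $\chi\in C_c^\infty(0,1)$ gives
\[
\frac s{\bar v}\,\frac{\bar c^2}{\bar c^2-\bar v^2}\,f_0'+\Big(\Big(\frac s{\bar v}\Big)'+s\beta\Big)f_0=0\quad\text{in }(0,1).
\]
By (H1) and (H3), the coefficients are smooth on $[0,1]$ and the leading one is positive. So $f_0$ extends smoothly to $[0,1]$. Now take $\chi(0)\ne0$ and integrate by parts. The boundary term gives $f_0(0)=0$, and hence $f_0=0$ on $[0,1]$.

\emph{Step 3. The angular modes.} In polar coordinates $(s,\vartheta)$, an integration by parts gives
\[
Q_U(f)=\int_{\R^2}\big[\alpha_1f_s^2+\alpha_2s^{-2}f_\vartheta^2+\alpha_0f^2\big]dx .
\]
The coefficients are radial, $c_0\le\alpha_1,\alpha_2\le C$, and $\alpha_0$ is bounded and vanishes outside $B_1$. Thus $Q_U$ is diagonal in the angular Fourier decomposition. By Step 2, the radial part contributes $\int\alpha_1(f_0')^2dx$. This is nonnegative, and it vanishes only if $f_0\equiv0$.

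A term $\gamma(s)\cos l\vartheta$ or $\gamma(s)\sin l\vartheta$ with $l\ge1$ contributes $\pi$ times
\[
Q_l(\gamma)=\int_0^\infty\big[\alpha_1\gamma'^2+l^2\alpha_2s^{-2}\gamma^2+\alpha_0\gamma^2\big]s\,ds .
\]
Differentiating \eqref{ELU} in $x_1$ shows that $\gamma_*=-U'=\bar\rho\bar v$ solves
\[
-s^{-1}(s\alpha_1\gamma_*')'+\alpha_2s^{-2}\gamma_*+\alpha_0\gamma_*=0 .
\]
Since $\gamma_*>0$ on $(0,\infty)$, it follows that
\[
Q_l(\gamma)=\int_0^\infty\Big[\alpha_1\Big(\gamma'-\frac{\gamma_*'}{\gamma_*}\gamma\Big)^2+(l^2-1)\alpha_2\frac{\gamma^2}{s^2}\Big]s\,ds
\]
for $\gamma\in C_c^\infty(0,\infty)$. As $|\gamma_*'/\gamma_*|\le C/s$, the identity extends by density to all $\gamma$ with $\int(\gamma'^2+\gamma^2/s^2)s\,ds<\infty$.

All contributions are therefore nonnegative, and $Q_U(f)\le0$ forces $f=e\cdot\nabla U$ for some $e\in\R^2$. But $\int\nabla U\otimes Z$ is a positive multiple of the identity, so $\int fZ=0$ gives $e=0$. This contradicts \eqref{limitf}.
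\end{proof}

From now on $n$, $\Lambda$ and $\delta$ are fixed. They do not depend on $\ep$.

\subsection{Limiting behavior}

We begin with the remainder in \eqref{split}.

\begin{lemma}\label{gamma}
Let $y=y(\ep)\in Y_\ep$ be arbitrary.
\begin{itemize}
\item[(a)] There are $(\psi,\mu,y)\in\mathcal A_\ep$ with $\mathcal R_\ep\le\mathcal R_0(U)+o(1)$.
\item[(b)] For any such family, $\mathcal R_\ep\to\mathcal R_0(U)$, $\phi(y+\cdot)\to U$ strongly in $H^1_{\rm loc}(\R^2)$, and
\begin{equation}\label{gtail}
\lim_{\ell\to\infty}\limsup_{\ep\to0^+}\int_{\Pi\setminus B_\ell(y)}b|g|^2=0 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Write $\hat\phi=\phi(y+\cdot)$. Let $\mathcal R^\ell_\ep$ and $\mathcal R_0^\ell$ be the functionals with the integration restricted to $B_\ell(y)$ and $B_\ell$. On $B_\ell(y)$ we have $b\to1$ uniformly. So \eqref{growth} and \eqref{Kloc} give
\begin{equation}\label{local}
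\mathcal R_\ep^\ell=\mathcal R_0^\ell(\hat\phi)+o(1)\quad\text{whenever $\hat\phi$ is bounded in }H^1(B_\ell).
\end{equation}

(a) Take $\varphi\in C_c^\infty(\R^2)$ with $\|N+\varphi-U\|_X<\delta$. Let $\psi=\mathcal K\zeta_y+\varphi_y$, and choose $\mu$ so that $\hat\phi(0)=N(0)+\varphi(0)$. Then $\hat\phi\to N+\varphi$ in $C^1_{\rm loc}$, and the triple is admissible for small $\ep$. For large $\ell$ we have $g=0$ outside $B_\ell(y)$. Hence $\mathcal R_\ep\to\mathcal R_0(N+\varphi)$ by \eqref{D}, \eqref{tail} and \eqref{local}. Now let $\varphi\to U-N$ in $X$ and take a diagonal family.

(b) By \eqref{coerc}, $\int b|g|^2\le C$. With the constraint, this bounds $\hat\phi$ in $H^1_{\rm loc}$. Consider a sequence along which $\hat\phi$ converges weakly to some $\phi_*$. Then $\phi_*\in N+X$ and $\|\phi_*-U\|_{L^2(B_3)}\le\delta$. By \eqref{D}, \eqref{tail} and \eqref{local},
\begin{equation}\label{lower}
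\mathcal R_\ep\ge\mathcal R_0^\ell(\hat\phi)+c_0\int_{\Pi\setminus B_\ell(y)}b|g|^2-\frac C\ell-o(1).
\end{equation}
As in Lemma \ref{exist}, $\mathcal R_0^\ell$ is weakly lower semicontinuous. Letting $\ep\to0$ and then $\ell\to\infty$, we get $\mathcal R_0(\phi_*)\le\mathcal R_0(U)$. So $\phi_*=U$ by Lemma \ref{planar}, and the whole family converges weakly.

Next use $\mathcal F_0\ge0=\mathcal F_0(U)$ and the uniform convexity of the integrand in $\xi$. They give
\[
\mathcal R^\ell_0(\hat\phi)\ge\mathcal R_0^\ell(U)+c_0\|\nabla(\hat\phi-U)\|^2_{L^2(B_\ell)}-o(1).
\]
Insert this in \eqref{lower}. Since $\mathcal R_0^\ell(U)\to\mathcal R_0(U)$ as $\ell\to\infty$, all three assertions follow.
\end{proof}

In the rest of the section $(\psi,\mu,y)$ is a maximizer from Lemma \ref{exist}, and $y=(R,0)$. The logarithmic part of the energy determines $R$.

\begin{lemma}\label{where}
The maximizers satisfy the conclusions of Lemma \ref{gamma}(b), and
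\[
|\ep R-1|\le C\big(\ln\tfrac1\ep\big)^{-1/2}.
\]
In particular, both inequalities defining $\mathcal A_\ep$ are strict for small $\ep$.
\end{lemma}

\begin{proof}
A maximizer minimizes $\mathcal R_\ep$ among admissible triples with the same $y$, so Lemma \ref{gamma}(b) applies to it. Compare it with the triple given by Lemma \ref{gamma}(a) at the point $(1/\ep,0)$. This yields
\begin{equation}\label{Wmax}
\mathcal W(y)\ge\mathcal W((1/\ep,0))-o(1).
\end{equation}
By \eqref{W} and \eqref{Kloc}, uniformly on $Y_\ep$,
\[
\mathcal W(y)=\frac{\kappa^2}{8\pi}\big(1-(\ep y_1-1)^2\big)\ln\frac1\ep+O(1).
\]
The estimate follows.
\end{proof}

We now show that the penalty only changes the Bernoulli function. We use the following interior regularity theorem \cite[Chapter 4]{LU}. Let $\phi$ be an $H^1$ weak solution of $\dv\mathbf A(x,\phi,\nabla\phi)=A_0(x,\phi,\nabla\phi)$. Suppose that the coefficients are smooth, that $c_0I\le\mathbf A_\xi\le CI$, and that
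\[
|\mathbf A|+|\mathbf A_x|+|\mathbf A_t|+|A_0|\le C(1+|\xi|).
\]
Then $\phi$ is locally $C^{1,\alpha}$, with bounds that depend only on these constants, the domains and $\|\phi\|_{H^1}$. Schauder estimates then bound the higher derivatives.

\begin{lemma}\label{core}
For small $\ep$ the maximum in $\mathcal F$ is attained at a unique $\lambda$, which tends to $0$. Moreover $\phi(y+\cdot)\to U$ in $C^\infty_{\rm loc}(\R^2)$, and $\phi<0$ on $\overline{B_4(y)}\setminus B_{1+o(1)}(y)$. Let $L=L^\lambda$ in $B_2(y)$ and $L=L^\infty$ elsewhere. Then
\begin{equation}\label{EL}
\int_\Pi\big[(L_\xi-\xi_\infty)\cdot\nabla\varphi+bL_t\varphi\big]=0\quad\text{for all }\varphi\in\mathcal H,\qquad -\int_\Pi bL_t=\kappa .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{growth} and the strong convergence in $H^1(B_3)$, the function of $\lambda$ maximized in $\mathcal F$ converges to $-|\lambda|^2/(2n)$ in $C^2(\{|\lambda|\le\Lambda\})$. So it has a unique maximum point, which is nondegenerate and tends to $0$. By the implicit function theorem, directional derivatives of $\mathcal F$ can be computed with $\lambda$ frozen.

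Let $\tilde L=(1-\eta_y)L^\infty+\eta_yL^\lambda$ and $\nu=n\int\phi Z_y$. By Lemma \ref{where} we may vary $\psi$ and $\mu$ freely. Since $\int Z=0$, we obtain \eqref{EL} with $\tilde L$ in place of $L$ and with the extra term $\int\varphi\,\nu\cdot Z_y$ in the first identity. The vector $\nu$ is bounded. By \eqref{growth}, the regularity theorem applies on each $B_\ell(y)$, uniformly in $\ep$. This gives the convergence in $C^\infty_{\rm loc}$. As $U<0$ for $s>1$, the assertion about the sign of $\phi$ follows. Consequently $\tilde L$ and $L$ agree, with their derivatives, along the solution.

It remains to prove that $\nu=0$. Keep $\psi$ and $\mu$ fixed and move $y$ slightly to $y'$. The triple remains admissible by Lemma \ref{where}. On the set $\{\phi>0\}\cap B_4(y)$ we have $\eta_{y'}=1$, and on the rest of $B_4(y)$ all the Lagrangians equal $L^\infty$. So the only term of $\mathcal E$ that changes is $-\frac n2|\int\phi Z_{y'}|^2$, and it has a local maximum at $y'=y$. The derivative of $y'\mapsto\int\phi Z_{y'}$ at $y$ converges to the invertible matrix $\int\nabla U\otimes Z$. Hence $\nu=0$.
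\end{proof}

The last cap to remove is the truncation of the speed. Near the axis the equation for $\phi$ is singular, so we pass to the velocity potential in $\R^3$. Let $\Omega\subset\R^3$ be the complement of the solid torus with cross-section $\overline{B_2(y)}$. In $\Omega$ define $\bv$ by $(v_z,-v_r)=L^\infty_\xi(\xi)$ and $v_\theta=0$, and put $\bu=\bv+W\be_z$.

\begin{lemma}\label{far}
The field $\bu$ is smooth and irrotational in $\Omega$, and belongs to $H^m(\Omega)$ for all $m$. It satisfies
\begin{equation}\label{decay}
|\bu(x)|\le C/|x-y|\quad\text{for }|x-y|\ge6 .
\end{equation}
For small $\ep$ the arguments of $L$ are physical everywhere.
\end{lemma}

\begin{proof}
By \eqref{growth} and \eqref{Linf}, $|\bu|\le C(|a|+|g|)$. In particular $\bu\in L^2(\Omega)$. Regard $J$, with $(k,S)=(W^2/2,0)$, as a radial function on $\R^3$. Then $c_0I\le D^2J\le CI$, and Legendre duality gives
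\[
\nabla J(\bv)=-W\be_z+b^{-1}(\psi_r\be_z-\psi_z\be_r).
\]
The right-hand side is divergence free in $\R^3$, since $\psi$ is a limit in $\mathcal H$ of functions in $C_c^\infty(\Pi)$.

We claim that $\int\bu\cdot\curl\mathbf Y=0$ for all $\mathbf Y\in C_c^\infty(\Omega;\R^3)$. After averaging over rotations we may take $\mathbf Y$ axisymmetric. The integral is then $2\pi\int_\Pi(L_\xi-\xi_\infty)\cdot\nabla(rY_\theta)$. Near the axis $rY_\theta=O(r^2)$ and $\nabla(rY_\theta)=O(r)$, so $rY_\theta\in\mathcal H$. The claim follows from \eqref{EL}.

Thus on any ball $\mathcal B\subset\Omega$ we have $\bv=\nabla\Phi$ with $\dv\nabla J(\nabla\Phi)=0$. By difference quotients, the Cartesian components of $\bu$ solve the uniformly elliptic equation
\begin{equation}\label{lin}
\dv\big(D^2J(\bv)\nabla u_i\big)=0 .
\end{equation}
By the De Giorgi--Moser theorem \cite[Chapter 8]{GT}, $\bu$ is H\"older continuous, and $|\bu|^2$ at the center of $\mathcal B$ is at most $C$ times its mean over $\mathcal B$. Schauder theory shows that $\bu$ is smooth with bounded derivatives. Summing the interior $H^m$ estimates for \eqref{lin} over unit balls, and using Lemma \ref{core} near $\partial\Omega$, we get $\bu\in H^m(\Omega)$.

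Now let $d=|x-y|\ge6$, and let $\mathcal B$ be a ball of radius $d/2$ centered at a point with meridian coordinates $x$. On $\mathcal B$ we have $|a|\le C/d$. If $d\le R/2$, then $b\ge c_0$ on $\mathcal B$, and each circle about the axis meets $\mathcal B$ in an arc of length at most $Cd$. If $d>R/2$, then $2\pi r=2\pi b/\ep\le Cd\,b$. In both cases
\[
\int_{\mathcal B}|g|^2\,d\mathbf x\le Cd\int_\Pi b|g|^2\le Cd .
\]
The mean of $|\bu|^2$ over $\mathcal B$ is therefore at most $C/d^2$, which is \eqref{decay}.

By \eqref{decay} there is an $\ell$, independent of $\ep$, such that $M(|\bv|)<M_1$ outside $B_\ell(y)$. Inside $B_\ell(y)$ the arguments are physical for small $\ep$, by Lemma \ref{core} and the choice of $M_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
Let $y^\ep=y$. Define $(\rho,\bv,S)$ by \eqref{fields} on $B_2(y)$. In $\Omega$ take $\bv$ as above, $S=0$ and $\rho=\varrho(|\bv|)$. The two definitions match smoothly, because $\phi<0$ near $\partial B_2(y)$. By Lemmas \ref{euler}, \ref{core} and \ref{far}, these fields solve \eqref{steady} off the axis, and by continuity on it. So $\bu=\bv+W\be_z$ gives a travelling wave.

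In $\Omega$ we have
\begin{equation}\label{bout}
h(\rho,0)=Wu_z-\tfrac12|\bu|^2 .
\end{equation}
Hence $\rho-1$ is a smooth function of $\bu$ that vanishes at $\bu=0$. Also $\rho\ge c_0$ at physical points. With Lemma \ref{far} this proves (i). The azimuthal vorticity is $\omega=-bL_t$, and its integral is $\kappa$ by \eqref{EL}. The rest of (ii), and (iii), follow from Lemmas \ref{where} and \ref{core}. Part (iv) holds because $\Sigma\equiv0$ if $\bar S\equiv0$, and $\sigma\equiv0$ if $\bar w\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

The estimate for $R$ in Lemma \ref{where} is too rough to give the constant in \eqref{moore}. We use a virial identity instead, as Saffman \cite{Sa} did for incompressible rings. We keep the notation of Section 2 and set
\[
\mathbf m=\rho\bu-(\rho-1)W\be_z,\qquad \tilde p=p-p_\infty-Wu_z .
\]
Since $P_h(0,0)=1$, equation \eqref{bout} shows that in $\Omega$
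\begin{equation}\label{outer}
\mathbf m\cdot\bu=|\bu|^2+O\big((W^2+|\bu|^2)|\bu|^2\big),\qquad
\tilde p=-\tfrac12|\bu|^2+O\big((W^2+|\bu|^2)|\bu|^2\big).
\end{equation}

\begin{lemma}\label{virial}
As $\ep\to0^+$,
\[
\kappa WR=-\int_\Pi\frac rR\,(\mathbf m\cdot\bu+3\tilde p)\,dx+o(1).
\]
\end{lemma}

\begin{proof}
Since $\rho\bv=\mathbf m-W\be_z$, the equations \eqref{steady} give
\[
\sum_i\partial_i(m_i\bu)+\nabla\tilde p=W(\partial_z\bu-\nabla u_z).
\]
The scalar product of the right-hand side with $\mathbf x=r\be_r+z\be_z$ is $Wr\omega$. The functions $m_i\bu$ and $\tilde p$ are integrable on $\R^3$, because they are $O(|\bu|^2)$ in $\Omega$. We may therefore multiply by $\mathbf x$ and integrate by parts, using a cutoff at infinity. The result is
\[
-\int_\Pi r\,(\mathbf m\cdot\bu+3\tilde p)\,dx=W\int_\Pi r^2\omega\,dx=W\big(\kappa R^2+O(R)\big).
\]
Here we used that $\omega$ is bounded, is supported in $B_2(y)$ and has integral $\kappa$. Divide by $R$.
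\end{proof}

Below, $o_*(1)$ denotes a quantity $q$ with $\lim_{\ell\to\infty}\limsup_{\ep\to0^+}|q|=0$. We write $\Pi_\ell=\Pi\setminus B_\ell(y)$.

\begin{lemma}\label{kinetic}
The kinetic energy outside the core satisfies
\[
\int_{\Pi_\ell}\frac rR\,|\bu|^2\,dx=\frac{\kappa^2}{2\pi}\Big(\ln\frac{8R}\ell-2\Big)+o_*(1).
\]
\end{lemma}

\begin{proof}
Let $V=(u_z,-u_r)=L_\xi-\xi_\infty$. Note that $r/R=b/(\ep R)$ and $\ep R\to1$. On $\Pi_\ell$ we have
\[
|\bu|^2=|a|^2+2a\cdot(V-a)+|V-a|^2 ,
\]
and we treat the three terms in turn.

Integration by parts gives $\int_{B_\ell}|\nabla N|^2=\int\zeta N+\frac{\kappa^2}{2\pi}\ln\ell$. So by \eqref{a} and \eqref{Kloc},
\[
\int_{\Pi_\ell}\frac rR|a|^2=\frac1{\ep R}\int_\Pi\zeta_y\mathcal K\zeta_y-\int_{B_\ell}|\nabla N|^2+o(1)=\frac{\kappa^2}{2\pi}\Big(\ln\frac{8R}\ell-2\Big)+o(1).
\]

For the second term take $\varphi=\mathcal K\zeta_y$ in \eqref{EL}. This gives
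\[
\int_\Pi b\,a\cdot(V-a)=\int_\Pi(\omega-\zeta_y)\,\mathcal K\zeta_y .
\]
Since $\int(\omega-\zeta_y)=0$ exactly, the large constant in \eqref{Kloc} drops out. With $\bar V=-\bar v\,x/s$, the right-hand side converges to
\[
-\int_{\R^2}N\dv(\bar V-\nabla N)=\int_{B_\ell}\nabla N\cdot(\bar V-\nabla N),
\]
because $\bar V=\nabla N$ outside $B_1$. The last integral is also the limit of $\int_{B_\ell(y)}b\,a\cdot(V-a)$. Hence $\int_{\Pi_\ell}b\,a\cdot(V-a)=o(1)$.

Finally, \eqref{Linf} gives $|V-a|^2\le C(|g|^2+\varpi)$ on $\Pi_\ell$. By \eqref{tail} and \eqref{gtail}, the third term contributes $o_*(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{a} and \eqref{coerc}, $\int_{\Pi_\ell}b|\bu|^2\le C\ln\frac1\ep$. Together with \eqref{decay}, this shows that the error terms in \eqref{outer} contribute $o_*(1)$ to the integral over $\Pi_\ell$ in Lemma \ref{virial}. On $B_\ell(y)$ we use Theorem \ref{thm1}(iii). With Lemma \ref{kinetic} we obtain
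\[
\kappa WR=\frac{\kappa^2}{4\pi}\Big(\ln\frac{8R}\ell-2\Big)+\int_{B_\ell}\big[3(p_\infty-\bar p)-\bar\rho(\bar v^2+\bar w^2)\big]dx+o_*(1).
\]
By \eqref{balance} and (H2),
\[
\int_{B_\ell}(p_\infty-\bar p)=\pi\ell^2\big(p_\infty-\bar p(\ell)\big)+\frac12\int_{B_\ell}\bar\rho\bar v^2=\frac{\kappa^2}{8\pi}+\frac12\int_{B_\ell}\bar\rho\bar v^2+O(\ell^{-2}).
\]
Therefore
\[
\frac{4\pi RW}\kappa=\ln(8R)-\frac12+\frac{4\pi^2}{\kappa^2}\int_0^\ell\bar\rho(\bar v^2-2\bar w^2)s\,ds-\ln\ell+o_*(1).
\]
The limit defining $A$ exists because $\bar\rho-1=O(s^{-2})$. Letting $\ep\to0^+$ and then $\ell\to\infty$ proves \eqref{moore}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

\begin{proof}
We repeat the construction of Section 2 on the half-plane $\Pi$, with $\sigma=0$ and
\[
b\equiv1,\qquad W=\frac{\kappa\ep}{4\pi},\qquad \phi=\psi-Wr-\mu,\qquad Y_\ep=\{\tfrac12\le\ep y_1\le2\}.
\]
The operator $\mathcal K$ now has the kernel $\frac1{2\pi}\ln(|x-\tilde x'|/|x-x'|)$, where $\tilde x'=(-r',z')$. Since $\zeta$ is radial,
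\[
\mathcal K\zeta_y(x)=N(x-y)+\frac\kappa{2\pi}\ln|x-\tilde y| .
\]
So \eqref{a} and the first line of \eqref{Kloc} hold. These are the only estimates of $\mathcal K$ used in Lemmas \ref{exist} and \ref{gamma}, which therefore remain valid. Lemma \ref{planar} is unchanged.

The splitting \eqref{split} holds with
\[
\mathcal W(y)=\frac12\int_\Pi\zeta_y\mathcal K\zeta_y-W\int_\Pi r\zeta_y=\frac{\kappa^2}{4\pi}\big(\ln(2y_1)-\ep y_1\big)+\frac12\int_{\R^2}\zeta N .
\]
The function $\tau\mapsto\ln\tau-\tau$ has a strict maximum at $\tau=1$. Hence \eqref{Wmax} gives $\ep R\to1$, and both constraints are again inactive. Lemma \ref{core} follows with the same proof.

It remains to replace Lemma \ref{far}. Extend $\psi$ to an odd function of $r$. Since $L^\infty$ is radial, the equation $\dv L^\infty_\xi(\xi_\infty+\nabla\psi)=0$ holds weakly outside $\overline{B_2(y)}\cup\overline{B_2(\tilde y)}$. Indeed, test functions that are even in $r$ contribute zero by symmetry, and the odd ones are covered by \eqref{EL}. The components of $\nabla\psi$ then solve a uniformly elliptic equation with coefficient matrix $L^\infty_{\xi\xi}$.

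Apply the De Giorgi--Moser estimate on discs of radius $d/2$, where $d\ge6$ is the distance from the center of the disc to $\{y,\tilde y\}$. With \eqref{a} and \eqref{coerc} it gives $|\nabla\psi|\le C/d$. As in Lemma \ref{far}, the arguments of $L$ are physical everywhere, and $\nabla\psi\in H^m(\R^2)$ for all $m$.

Lemma \ref{euler} with $b\equiv1$ now yields a solution of \eqref{steady} in $\Pi$. Its extension by reflection is smooth across $r=0$. Properties (i)--(iii) follow as in the proof of Theorem \ref{thm1}.
\end{proof}

\end{document}
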